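\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\Symb}{\mathsf{Symb}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
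\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}

\numberwithin{equation}{section}

\begin{document}

\title[Milnor $K$-theory inside Zakharevich $K$-theory]{The Milnor $K$-theory of the base field\linebreak inside Zakharevich $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of characteristic zero and let $n\geq 2$ be even. We prove that the Milnor $K$-group $K_n^M(k)\otimes\Qb$ is a natural direct summand of the Zakharevich $K$-group $K_n(\Var)\otimes\Qb$. It lies in a larger summand, which we describe by generators and relations. The retraction is a new higher motivic measure, obtained by integrating over branches of curves. The classes coming from $K_n^M(k)$ survive the inversion of the Lefschetz class, but they are annihilated by $[\Gm]$ and have trivial motivic realisation.
\end{abstract}

\maketitle

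\section{Introduction}

Cutting a variety $X$ over a field $k$ along a closed subvariety $Z$ gives the relation
\[
[X]=[Z]+[X\setminus Z]
\]
which defines the Grothendieck ring $K_0(\Var)$. Zakharevich \cite{zak,zakL} realised this ring as $\pi_0$ of a spectrum $K(\Var)$, and a basic problem is to understand what the higher homotopy groups $K_n(\Var)$ measure. Torsion classes were found by Campbell, Wolfson and Zakharevich \cite{cwz}, and a presentation of $K_1(\Var)$ was given by Ng \cite{ng}. Braunling and Groechenig \cite{bg} showed that the Quillen $K$-groups of $\Zb$, and of rings of integers in CM fields, split off after localising $K(\Var)$ at $\Gm$ or at an abelian variety. They deduced that for $k=\Cb$ the group $K_n(\Var)$ has infinite rank for odd $n\geq 3$.

Those classes come from actions of arithmetic groups, and they are detected on cohomology by the realisations of \cite{bgn}. One would like to know whether the $K$-theory of $k$ itself appears in $K(\Var)$. The obvious candidates come from $k^\times$ acting on $\Gm$ by multiplication. Cohomology cannot detect them, since it is acted on trivially by a connected group. In this article we show that they are nevertheless non-zero, and we determine all rational relations among them.

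The statement requires two pieces of notation. Let $Y$ be a variety. The group $\Oo(Y)^\times$ acts on $Y\times\Gm$ by scaling the second factor, so every symbol
\[
\sigma\in\Lambda^n\big(\Oo(Y)^\times\otimes\Qb\big)=H_n\big(\Oo(Y)^\times;\Qb\big)
\]
defines a class $\langle Y,\sigma\rangle\in K_n(\Var)_\Qb$. For $Y=\Spec k$ and $\sigma=a_1\wedge\dots\wedge a_n$ we call this class $\langle a_1,\dots,a_n\rangle$. Secondly, let $\Symb_n(k)$ be the $\Qb$-vector space generated by all pairs $[Y,\sigma]$, subject to linearity in $\sigma$ and the relations
\[
[Y,\sigma]=[Z,\sigma]+[Y\setminus Z,\sigma],\qquad [Y\times\Ab^1,\sigma]=[Y,\sigma].
\]

\begin{theorem}\label{intro1}
Let $k$ be a field of characteristic zero and let $n\geq 2$ be even.
\begin{enumerate}
\item The rule $\{a_1,\dots,a_n\}\mapsto\langle a_1,\dots,a_n\rangle$ identifies the Milnor $K$-group $K_n^M(k)_\Qb$ with a direct summand of $K_n(\Var)_\Qb$.
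\item The rule $[Y,\sigma]\mapsto\langle Y,\sigma\rangle$ identifies $\Symb_n(k)$ with a direct summand of $K_n(\Var)_\Qb$.
\end{enumerate}
Both splittings are natural in $k$. In odd degrees all the classes $\langle Y,\sigma\rangle$ vanish.
\end{theorem}

This is proved as Theorem \ref{thm1}. Since $K_2^M(k)=K_2(k)$, it shows in particular that Quillen's $K_2(k)_\Qb$ is a summand of $K_2(\Var)_\Qb$.

The main task is to construct a retraction, and the idea is as follows. A formal branch of a curve on a variety has no preferred parameter. A choice of coordinates on the variety singles one out, to first order and up to a root of unity, by normalising the leading coefficient of the first non-constant coordinate. Thus $n+1$ choices of coordinates attach a symbol of length $n$ to every branch. We integrate this symbol over all branches. Each branch lies generically in exactly one piece of a partition, so the integral is additive, and it turns out to be an $n$-cocycle on $K(\Var)$. For the action of $k^\times$ on $\Gm$, the contributions that remain come from the branches at $0$ and $\infty$, and they add up to a factor $1+(-1)^n$.

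Integration over unparametrised arcs with respect to the Euler characteristic was studied by Gusein-Zade, Luengo and Melle-Hern\'andez \cite{glm}, in connection with A'Campo's formula \cite{acampo}. We work directly with a formula of A'Campo's type and justify it by weak factorisation, following Bittner's treatment of the motivic nearby fibre \cite{bittner2}. The use of a measure to map scissors congruence $K$-theory to homology is in the spirit of \cite{trace}. Igusa's higher torsion invariants \cite{igusa}, which are additive and live in even Chern degree, suggested that such a cocycle should exist. They play no role in the proof.

Over an algebraically closed field there is no need to rationalise (Corollary \ref{cor}).

\begin{corollary}
For every even $n\geq 2$, the group $K_n^M(\Cb)$ is a direct summand of $K_n(\Var_\Cb)$. In particular, the rank of $K_n(\Var_\Cb)$ is at least $2^{\aleph_0}$.
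\end{corollary}

The last part of the article locates the new classes relative to the usual localisations and realisations. We write $\Lb=[\Ab^1]$, and we call the summand in Theorem \ref{intro1}(1) the \emph{Milnor summand}.

\begin{theorem}\label{intro2}
Let $k$ be a field of characteristic zero and let $n\geq 2$ be even.
\begin{enumerate}
\item The summand $\Symb_n(k)$ is annihilated by $[\Gm]$. It therefore injects into $K_n(\Var)_\Qb[\Lb^{-1}]$ and maps to zero in $K_n(\Var)_\Qb[\Gm^{-1}]$.
\item The Milnor summand is killed by the realisation in Voevodsky motives, and hence by every realisation which factors through it.
\item Let $k_0\subset k$ be an algebraically closed subfield, and let $t_1,\dots,t_n\in k$ be algebraically independent over $k_0$. Multiplication by $\langle t_1,\dots,t_n\rangle$ defines an injection
\[
K_0(\Var_{k_0})_\Qb/([\Gm])\hookrightarrow K_n(\Var_k)_\Qb.
\]
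For $k=\Cb$, the annihilator of the Milnor summand in $K_0(\Var)_\Qb$ is the ideal $([\Gm])$.
\end{enumerate}
\end{theorem}

This is proved as Theorem \ref{thm2}. Our method reaches only the Milnor part of Quillen's $K_*(k)_\Qb$. We do not know whether the other Adams eigenspaces of even weight, beginning with the indecomposable part of $K_3(k)_\Qb$, embed in a similar way.

\section{Preliminaries}

\subsection{Conventions}

All fields have characteristic zero. A variety is a reduced separated scheme of finite type over a field, which is $k$ unless stated otherwise. A \emph{partition} of a variety is a finite decomposition into locally closed subvarieties. Any two partitions have a common refinement into smooth quasi-projective pieces $V_1,\dots,V_r$ such that each $V_1\cup\dots\cup V_j$ is closed. Consequently, an invariant which satisfies the scissors relation is additive on all partitions.

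For a scheme $Y$ we put $U(Y)=\Oo(Y)^\times\otimes\Qb$ and write this group additively. Exterior powers are taken over $\Qb$. Pullbacks of elements of $\Lambda^nU(Y)$ are denoted by the same letter. The residue field of a point $s$ is $\kappa(s)$.

\subsection{Zakharevich \texorpdfstring{$K$}{K}-theory and group actions}\label{sec:K}

We use the original definition \cite[\S 2]{zak}. For its comparison with the model of \cite{cam}, see \cite{cz}. The objects of the category $\Wc$ are finite families of non-empty varieties. A morphism $(X_i)_{i\in I}\to(Y_j)_{j\in J}$ consists of a map $\pi\colon I\to J$ and immersions $X_i\to Y_{\pi(i)}$ which form a disjoint covering family of each $Y_j$. In particular, their images partition each $Y_j$. For a finite pointed set $T$, let $\Wc(T)$ be the analogous category in which the members of a family are labelled by non-base points of $T$ and morphisms preserve labels. Then $K(\Var)$ is the spectrum of the $\Gamma$-space $T\mapsto N\Wc(T)$. A class $[Y]\in K_0(\Var)$ acts on $K_n(\Var)$ through the functor $Y\times -$.

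An action of an abstract group $G$ on a variety $X$ is a functor $BG\to\Wc$. It induces a map $\Sigma^\infty_+BG\to K(\Var)$, and therefore a homomorphism
\[
\cl_X\colon H_n(G;\Qb)\longrightarrow K_n(\Var)_\Qb .
\]
This homomorphism is natural in $G$ and depends only on the isomorphism class of the $G$-variety $X$. If $Z\subset X$ is closed and $G$-stable, then
\begin{equation}\label{eq:cladd}
\cl_X=\cl_Z+\cl_{X\setminus Z}.
\end{equation}
Indeed, the covering $(Z,X\setminus Z)\to(X)$ is a natural transformation of functors $BG\to\Wc$, and its source represents the sum.

For abelian $G$ we identify $\Lambda^n(G\otimes\Qb)$ with $H_n(G;\Qb)$ by
\begin{equation}\label{eq:shuffle}
g_1\wedge\dots\wedge g_n\longmapsto\sum_{\pi\in\Sigma_n}\sgn(\pi)\,[g_{\pi(1)}|\cdots|g_{\pi(n)}].
\end{equation}

\subsection{Grothendieck groups of varieties with symbols}

\begin{definition}
Let $S$ be a noetherian $\Qb$-scheme and $n\geq 0$. The $\Qb$-vector space $\Symb_n(S)$ is generated by the isomorphism classes $[Y,\sigma]$, where $Y$ is a separated $S$-scheme of finite type and $\sigma\in\Lambda^nU(Y)$. The relations are:
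\begin{itemize}
\item[(S1)] $[Y,\sigma]$ is linear in $\sigma$;
\item[(S2)] $[Y,\sigma]=[Z,\sigma]+[Y\setminus Z,\sigma]$ for every closed subscheme $Z\subset Y$;
\item[(S3)] $[Y\times\Ab^1,\sigma]=[Y,\sigma]$.
\end{itemize}
\end{definition}

By (S2) we may always replace $Y$ by $Y_{\mathrm{red}}$. For a field $F$, the space $\Symb_n(F)$ is a $K_0(\Var_F)$-module, and $\Symb_0(F)=K_0(\Var_F)_\Qb/([\Gm])$.

The groups $\Symb_n(S)$ have pullbacks along all morphisms and pushforwards along separated morphisms of finite type, and these satisfy base change. For $Z\subset S$ closed we have
\begin{equation}\label{eq:split}
\Symb_n(S)=\Symb_n(Z)\oplus\Symb_n(S\setminus Z).
\end{equation}
Generators and relations are of finite presentation. By the usual limit arguments, $\Symb_n$ therefore commutes with filtered colimits of noetherian rings whose colimit is noetherian.

\begin{lemma}\label{lem:torus}
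\begin{enumerate}
\item If $E\to Y$ is a Zariski locally trivial fibration in affine spaces, then $[E,\sigma]=[Y,\sigma]$ for all $\sigma\in\Lambda^nU(Y)$.
\item We have $[Y\times\Gm,\sigma]=0$ for all $\sigma\in\Lambda^nU(Y\times\Gm)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (S2) and (S3). For (2) we may assume that $Y$ is integral. Then $U(Y\times\Gm)=U(Y)\oplus\Qb x$, where $x$ is the coordinate on $\Gm$. So $\sigma=\sigma_0+x\wedge\sigma_1$, with $\sigma_0$ and $\sigma_1$ pulled back from $Y$. The class of $\sigma_0$ vanishes by (S2) and (S3). The class of $x\wedge\sigma_1$ equals its own negative, because of the automorphism $x\mapsto x^{-1}$.
\end{proof}

The next lemma is the analogue of a standard fact on relative Grothendieck rings, see \cite[\S 1.1]{cll}.

\begin{lemma}\label{lem:pointwise}
Let $S$ be a variety.
\begin{enumerate}
\item An element of $\Symb_n(S)$ is determined by its fibres in $\Symb_n(\kappa(s))$, where $s$ runs through all scheme-theoretic points of $S$.
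\item Suppose that elements $m_s\in\Symb_n(\kappa(s))$ are given for all $s\in S$. Assume that every integral closed $Z\subset S$ has a dense open subset $Z'$ such that the $m_s$ with $s\in Z'$ are the fibres of an element of $\Symb_n(Z')$. Then the $m_s$ are the fibres of an element of $\Symb_n(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element which vanishes at a generic point of $S$ vanishes on a neighbourhood of that point. Both assertions now follow from \eqref{eq:split} by noetherian induction.
\end{proof}

\section{Retracts from branches of curves}

\subsection{Construction of the incoming map}

For a variety $Y$, let $G=\Oo(Y)^\times$ act on $Y\times\Gm$ by $g\cdot(y,x)=(y,g(y)x)$. For $\sigma\in\Lambda^nU(Y)$ we put $\langle Y,\sigma\rangle=\cl_{Y\times\Gm}(\sigma)$.

\begin{proposition}\label{prop:in}
For $n\geq 1$, the rule $[Y,\sigma]\mapsto\langle Y_{\mathrm{red}},\sigma\rangle$ defines a $K_0(\Var)$-linear map
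\[
i\colon\Symb_n(k)\longrightarrow K_n(\Var)_\Qb .
\]
It is zero if $n$ is odd.
\end{proposition}

\begin{proof}
Relation (S1) is clear, and (S2) follows from \eqref{eq:cladd}. For (S3) it then suffices to show that $\langle Y\times\Gm,\sigma\rangle=0$ for $\sigma\in\Lambda^nU(Y)$.

Let $G\times G$ act on $X=Y\times\Gm\times\Gm$ by scaling the last two factors. For $(p,q)\in\Zb^2$, let $\phi(p,q)$ be the image of $\sigma$ under the homomorphism $g\mapsto(g^p,g^q)$, followed by $\cl_X$. Then $\phi$ is a homogeneous polynomial of degree $n$ with coefficients in $K_n(\Var)_\Qb$. The automorphism $(y,x_1,x_2)\mapsto(y,x_1,x_1^qx_2)$ of $X$ intertwines the actions of $G$ attached to $(1,0)$ and to $(1,q)$. Hence $\phi(1,q)$ does not depend on $q$. Its coefficient of $q^n$ is $\phi(0,1)=\langle Y\times\Gm,\sigma\rangle$, which must therefore vanish.

Linearity over $K_0(\Var)$ holds by construction. Finally, the automorphism $x\mapsto x^{-1}$ of $Y\times\Gm$ intertwines $g$ with $g^{-1}$, so that $\langle Y,\sigma\rangle=(-1)^n\langle Y,\sigma\rangle$.
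\end{proof}

\subsection{Constructions from normal crossings compactifications}\label{sec:boundary}

Let $F$ be a field, and let $P$ be either $\Spec F$ or $\Pb^1_F$. Let $J$ be a finite set. For $w\in\Zb^J$ we write $w^\perp\subset\Qb^J$ for the orthogonal complement of $w$. Fix a function $\theta$ on $\Zb^J$ such that
\[
\theta(w)\in\Lambda^n(w^\perp)\quad\text{for all }w,\qquad\theta(0)=0.
\]
We consider $F$-varieties $V$ equipped with a morphism $p\colon V\to P$ and a tuple of units $z=(z_j)_{j\in J}$.

Suppose first that $V$ is smooth and quasi-projective. A \emph{good compactification} of $V$ is a smooth projective variety $X$, containing $V$ as a dense open subset, such that $p$ extends to $X$ and $D=X\setminus V$ is a simple normal crossings divisor. Good compactifications exist by Hironaka's theorem. Let $D_\alpha$ be the components of $D$, and put
\[
D_\alpha^\circ=D_\alpha\setminus\bigcup_{\beta\neq\alpha}D_\beta,\qquad w_\alpha=(\ord_{D_\alpha}z_j)_{j\in J}\in\Zb^J .
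\]
For $a\in w_\alpha^\perp\cap\Zb^J$, the monomial $z^a$ is a unit on the open set $V\cup D_\alpha^\circ$. Restriction gives a linear map $w_\alpha^\perp\to U(D_\alpha^\circ)$, through which we regard $\theta(w_\alpha)$ as an element of $\Lambda^nU(D_\alpha^\circ)$. Define
\begin{equation}\label{eq:boundary}
\partial(V,z,\theta)=\sum_\alpha\big[D_\alpha^\circ,\theta(w_\alpha)\big]\in\Symb_n(P).
\end{equation}

We will use weak factorisation in the following form, see \cite[Theorems 0.1.1 and 0.3.1]{akmw} and \cite[\S 2]{bittner1}. Let $X_1$ and $X_2$ be smooth projective compactifications of $V$ with simple normal crossings boundary. They are connected by a chain of such compactifications, each of which maps to $X_1$ or to $X_2$. Every step of the chain is a blow-up or a blow-down whose centre is smooth, lies in the boundary, and has normal crossings with it.

\begin{proposition}\label{prop:boundary}
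The class \eqref{eq:boundary} is independent of the good compactification. It extends uniquely to arbitrary $V$ so as to be additive on partitions. The extension is linear in $\theta$ and vanishes if $V$ is finite. It commutes with extension of the field $F$ and with pushforward along $\Pb^1_F\to\Spec F$.
\end{proposition}

\begin{proof}
\textit{(Step 1)} We prove independence. By weak factorisation it suffices to blow up a good compactification $X$ along a smooth connected $Z\subset D$ which has normal crossings with $D$. Let $e\geq 2$ be the codimension of $Z$, and let $D_1,\dots,D_m$ be the components containing $Z$. Let $Z^\circ$ be the complement in $Z$ of all other components of $D$.

The exceptional divisor $E$ has order vector $w_1+\dots+w_m$. Its open stratum $E^\circ$ is a Zariski locally trivial fibration over $Z^\circ$. The fibre is the complement of $m$ independent hyperplanes in $\Pb^{e-1}$, that is, $\Gm^{m-1}\times\Ab^{e-m}$. The open stratum of the strict transform of $D_\alpha$ is $D_\alpha^\circ\setminus Z$.

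If $m\geq 2$, then $Z$ meets no $D_\alpha^\circ$, and the term of $E$ is zero by Lemma \ref{lem:torus}(2). So \eqref{eq:boundary} is unchanged.

If $m=1$, then $Z$ meets only $D_1^\circ$, and it does so in $Z^\circ$. The divisor $E$ has order vector $w_1$. For $a\in w_1^\perp\cap\Zb^J$, the monomial $z^a$ is a unit near $Z^\circ$, so its restriction to $E^\circ$ is pulled back from $Z^\circ$. By Lemma \ref{lem:torus}(1), the term of $E$ equals $[Z^\circ,\theta(w_1)]$. This is exactly what has been removed from the term of $D_1$.

\textit{(Step 2)} Let $V$ be smooth and quasi-projective, and let $Z\subset V$ be smooth and closed. We show that
\[
\partial(V,z,\theta)=\partial(Z,z,\theta)+\partial(V\setminus Z,z,\theta).
\]
We may assume that $V$ is connected and $Z\neq V$. Choose a good compactification $X$ in which the closure $\overline Z$ is smooth and has normal crossings with $D$. No component of $\overline Z$ lies in $D$, so $\overline Z$ is transverse to all strata of $D$. Hence $\overline Z$ is a good compactification of $Z$, and
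\[
\partial(Z,z,\theta)=\sum_\alpha[D_\alpha^\circ\cap\overline Z,\theta(w_\alpha)].
\]
The blow-up of $X$ along $\overline Z$ is a good compactification of $V\setminus Z$. The new boundary components have order vector $0$, since the $z_j$ are units along $Z$. They do not contribute, and so
\[
\partial(V\setminus Z,z,\theta)=\sum_\alpha[D_\alpha^\circ\setminus\overline Z,\theta(w_\alpha)].
\]
The assertion follows from (S2).

\textit{(Step 3)} For arbitrary $V$, choose a partition into smooth quasi-projective pieces and add up their classes. By Step 2 and passage to common refinements, the sum is independent of the partition and is additive. The remaining assertions can be read off from \eqref{eq:boundary}.
\end{proof}

\subsection{Integration over branches}\label{sec:integral}

Let $A$ be a finite set, let $V$ be a $k$-variety, and let $f=(f_j)_{j\in A}$ be a tuple of regular functions on $V$. A branch on $V$ has a centre $c\in(\Pb^1)^A$, a set $J\subset A$ of functions which are non-constant along it, and a vector $w$ of contact orders at $c$. The following definitions are modelled on this picture.

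An \emph{integrand} on $A$ is a function $\Theta$ which assigns an element $\Theta(J,w)\in\Lambda^n(w^\perp)$ to every non-empty $J\subset A$ and every $w\in\Zb_{>0}^J$. We set $\Theta(J,w)=0$ for all other $w\in\Zb^J$.

Let $c$ be a scheme-theoretic point of $(\Pb^1_k)^A$, with coordinates $c_j\in\Pb^1(\kappa(c))$. On $V_{\kappa(c)}$ put
\[
z_j=\begin{cases}f_j-c_j&\text{if }c_j\neq\infty,\\ 1/f_j&\text{if }c_j=\infty.\end{cases}
\]
Let $V_{c,J}\subset V_{\kappa(c)}$ be the locally closed subvariety on which $f_j=c_j$ for all $j\notin J$, and on which $z_j$ is defined and invertible for all $j\in J$. Using Proposition \ref{prop:boundary} with $P=\Spec\kappa(c)$, define
\begin{equation}\label{eq:Ic}
I_c=\sum_{\emptyset\neq J\subset A}\partial\big(V_{c,J},(z_j)_{j\in J},\Theta(J,-)\big)\in\Symb_n(\kappa(c)).
\end{equation}
A boundary divisor can contribute to the term of $J$ only if every $z_j$ with $j\in J$ vanishes along it.

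\begin{lemma}\label{lem:I}
There is a unique element $I\in\Symb_n((\Pb^1_k)^A)$ whose fibre at every point $c$ is $I_c$.
\end{lemma}

\begin{proof}
We verify the hypothesis of Lemma \ref{lem:pointwise}(2). Let $Z\subset(\Pb^1)^A$ be integral with generic point $\eta$. After shrinking $Z$, each coordinate $c_j$ is either everywhere finite or identically $\infty$ on $Z$. The $V_{c,J}$ are then the reduced fibres of a locally closed subscheme of $V\times Z$, on which the $z_j$ with $j\in J$ are units.

Partition $V_{\eta,J}$ into smooth quasi-projective pieces and choose a good compactification of each piece. After shrinking $Z$ again, the partition spreads out over $Z$. The compactifications spread out to smooth projective $Z$-schemes with relative simple normal crossings boundary $\bigcup_\alpha\mathcal D_\alpha$, such that the divisor of $z_j$ is $\sum_\alpha w_{\alpha,j}\mathcal D_\alpha$. Their fibres are good compactifications with the same order vectors. Formula \eqref{eq:boundary}, applied over $Z$ and summed over all pieces and all $J$, now defines an element of $\Symb_n(Z)$ with fibres $I_c$.
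\end{proof}

\begin{definition}
The \emph{integral over branches} $\int_{(V,f)}\Theta\in\Symb_n(k)$ is the pushforward of $I$ to $\Spec k$.
\end{definition}

By Proposition \ref{prop:boundary} and Lemma \ref{lem:pointwise}(1), the integral is linear in $\Theta$, additive on partitions of $V$, and compatible with extension of $k$. We need two further properties.

\begin{lemma}\label{lem:support}
Let $A_0\subset A$, and suppose that $(f_j)_{j\in A_0}\colon V\to\Ab^{A_0}$ has finite fibres. Then $\int_{(V,f)}\Theta$ does not depend on the values $\Theta(J,w)$ with $J\cap A_0=\emptyset$.
\end{lemma}

\begin{proof}
For such $J$ the variety $V_{c,J}$ is finite.
\end{proof}

The second property says that we may add functions on which the integrand does not depend. Let $A\subset A'$. An integrand $\Theta$ on $A$ has an \emph{extension} $\Theta'$ to $A'$, given by
\[
\Theta'(J',w')=\Theta(J'\cap A,\,w'|_{J'\cap A})
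\]
if $J'\cap A\neq\emptyset$, and by $\Theta'(J',w')=0$ otherwise. Here we use the inclusion $\Qb^{J'\cap A}\subset\Qb^{J'}$.

\begin{claim}\label{claim}
Let $f'=(f_j)_{j\in A'}$ be a tuple of regular functions on $V$ which extends $f$. Then $\int_{(V,f')}\Theta'=\int_{(V,f)}\Theta$.
\end{claim}

We postpone the proof to \S\ref{sec:claim}.

\subsection{Construction of the outgoing map}

A \emph{chart} on a variety $V$ is a morphism $V\to\Ab^N$ with finite fibres, for some $N$. We regard it as an ordered list of functions. Let $B_p$ be the abelian group generated by the isomorphism classes of tuples $(V;f^0,\dots,f^p)$, where the $f^l$ are charts on $V$, modulo the scissors relation in $V$. Omitting and repeating charts makes $B_\bullet$ a simplicial abelian group.

\begin{construction}\label{const:h}
There is a canonical homomorphism $h\colon K_n(\Var)\to H_n(B_\bullet)$.
\end{construction}

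\begin{proof}[Details]
For every variety choose a partition, together with a chart on each piece. Let $\mathbf X^0\to\dots\to\mathbf X^p$ be a $p$-simplex of $N\Wc$. Every member $V$ of the family $\mathbf X^0$ comes with an immersion into a member $X^l$ of $\mathbf X^l$, for each $l$. Cut $V$ into subvarieties, each of which lands in a single chosen piece of every $X^l$. Restricting the chosen charts, we obtain $p+1$ charts on each of these subvarieties. The sum of the resulting generators, over all subvarieties and all $V$, is an element of $B_p$. It does not depend on the way of cutting.

This defines a simplicial map $N\Wc\to B_\bullet$. For the face $d_0$, compatibility holds because the members of $\mathbf X^0$ partition those of $\mathbf X^1$. For the other faces and the degeneracies it is immediate. Summing separately over the members with a given label, we obtain a map of $\Gamma$-spaces
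\[
N\Wc(T)\longrightarrow\widetilde\Zb[T]\otimes B_\bullet .
\]
The spectrum of the target is the Eilenberg--MacLane spectrum of $B_\bullet$. We define $h$ to be the induced map on $\pi_n$.

Two systems of choices give homotopic maps of $\Gamma$-spaces. A simplicial homotopy is obtained by using the first system at an initial segment of the vertices of a simplex, and the second system at the remaining vertices. Hence $h$ does not depend on the choices, and it is natural in $k$.
\end{proof}

For a $G$-variety $X$, the composition $h\circ\cl_X$ is the map on rational homology induced by the simplicial map $BG\to N\Wc\to B_\bullet$.

We now define a cocycle on $B_\bullet$. Let $n\geq 1$, and let $(V;f^0,\dots,f^n)$ be a generator of $B_n$. Let $A_l$ be the ordered index set of $f^l$, and let $f$ be the tuple of all these functions, indexed by $A=A_0\sqcup\dots\sqcup A_n$. Suppose that $J\subset A$ meets every $A_l$, and let $w\in\Zb_{>0}^J$. Let $j_l$ be the first element of $J\cap A_l$. Let $e_l\in\Qb^J$ be the standard basis vector of index $j_l$, divided by $w_{j_l}$. Each $e_l$ has scalar product $1$ with $w$, so we may put
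\[
\Theta_n(J,w)=(e_1-e_0)\wedge(e_2-e_1)\wedge\dots\wedge(e_n-e_{n-1})\in\Lambda^n(w^\perp).
\]
If $J$ misses some $A_l$, we put $\Theta_n(J,w)=0$. Since the integral is additive, the formula
\[
\rho(V;f^0,\dots,f^n)=\int_{(V,f)}\Theta_n
\]
defines a homomorphism $\rho\colon B_n\to\Symb_n(k)$.

\begin{proposition}\label{prop:cocycle}
The homomorphism $\rho$ vanishes on boundaries.
\end{proposition}

\begin{proof}
Let $(V;f^0,\dots,f^{n+1})$ be a generator of $B_{n+1}$, and let $f$ be the tuple of all its functions, indexed by $A=A_0\sqcup\dots\sqcup A_{n+1}$. By Claim \ref{claim}, the value of $\rho$ on the $l$-th face is $\int_{(V,f)}\Theta^{(l)}$, where $\Theta^{(l)}$ is the extension of $\Theta_n$ from $A\setminus A_l$ to $A$. By Lemma \ref{lem:support}, it suffices to show that $\sum_l(-1)^l\Theta^{(l)}(J,w)=0$ whenever $J$ meets every $A_l$.

For such $J$, all the vectors $e_0,\dots,e_{n+1}$ are defined. Let $\iota_w$ denote contraction with $w$. For vectors $v_0,\dots,v_n$ having scalar product $1$ with $w$, we have
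\[
(v_1-v_0)\wedge\dots\wedge(v_n-v_{n-1})=\iota_w(v_0\wedge\dots\wedge v_n).
\]
The alternating sum in question is therefore $\iota_w\iota_w(e_0\wedge\dots\wedge e_{n+1})=0$.
\end{proof}

\begin{definition}
For $n\geq 1$, the map $r\colon K_n(\Var)_\Qb\to\Symb_n(k)$ is the $\Qb$-linear extension of $\rho\circ h$.
\end{definition}

\subsection{Proof of Claim \ref{claim}}\label{sec:claim}

By induction we may assume that $A'=A\sqcup\{*\}$. Write $g=f_*$. Let $I$ and $I'$ be the classes which Lemma \ref{lem:I} attaches to $(V,f,\Theta)$ and $(V,f',\Theta')$. We show that $I$ is the pushforward of $I'$ along the projection $(\Pb^1)^{A'}\to(\Pb^1)^A$. By Lemma \ref{lem:pointwise}(1), this can be checked over each point $c\in(\Pb^1)^A$.

Put $F=\kappa(c)$. For non-empty $J\subset A$, apply Proposition \ref{prop:boundary} with $P=\Pb^1_F$ and $p=g$ to define
\[
m_J=\partial\big(V_{c,J},(z_j)_{j\in J},\Theta(J,-)\big)\in\Symb_n(\Pb^1_F).
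\]
The pushforward of $\sum_Jm_J$ to $\Spec F$ is $I_c$. So it suffices to show that $\sum_Jm_J$ is the restriction of $I'$ to $\Pb^1_F$. We again argue pointwise. Let $d\in\Pb^1_F$. In the sum \eqref{eq:Ic} for $I'_{(c,d)}$, the term of $\{*\}$ is zero. It therefore remains to prove that the fibre of $m_J$ at $d$ is the sum of the terms of $J$ and $J\cup\{*\}$.

After extending $F$ to $\kappa(d)$, the point $d$ is rational. The variety $V_{c,J}$ is then partitioned into
\[
W_0=V_{(c,d),J}=\{g=d\},\qquad W_1=V_{(c,d),J\cup\{*\}},\qquad W_2,
\]
where $W_2$ is empty if $d\neq\infty$, and $W_2=\{g=0\}$ if $d=\infty$. By additivity, $m_J$ is a sum of three classes.

On $W_0$ the map $p$ is constant with value $d$, so the first class gives the term of $J$. On $W_2$ it is constant with a value different from $d$, so the third class has zero fibre at $d$.

For the second class, consider a good compactification $X$ of a smooth quasi-projective piece of $W_1$. The function $z_*$ is a unit on this piece, and it extends to a morphism $X\to\Pb^1$ whose zero locus is $p^{-1}(d)$. So $p^{-1}(d)$ is the union of those $D_\alpha$ along which $z_*$ has positive order. For these $\alpha$, the stratum $D_\alpha^\circ$ maps to $d$. For all other $\alpha$, it avoids $d$. Hence the fibre at $d$ is
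\[
\sum_{\alpha\,:\,\ord_{D_\alpha}z_*>0}\big[D_\alpha^\circ,\Theta(J,w_\alpha)\big].
\]
By the definition of $\Theta'$, this is the contribution of the piece to the term of $J\cup\{*\}$. \qed

\section{Proof of the first theorem}

We first compute the composition of the two maps.

\begin{proposition}\label{prop:retract}
For $n\geq 1$, the map $r\circ i$ is multiplication by $(1+(-1)^n)\,n!$ on $\Symb_n(k)$.
\end{proposition}

\begin{proof}
By (S2) it suffices to consider generators $[Y,\sigma]$ with $Y$ an affine variety. Choose a closed immersion $y=(y_1,\dots,y_N)\colon Y\to\Ab^N$. Since $h$ does not depend on choices, we may use the single chart $(y_1,\dots,y_N,x)$ on $V=Y\times\Gm$.

Let $g_1,\dots,g_n\in\Oo(Y)^\times$. Put $b_0=1$ and $b_l=g_1\cdots g_l$. The simplex $[g_1|\cdots|g_n]$ maps to $(V;f^0,\dots,f^n)\in B_n$, where
\[
f^l=(y_1,\dots,y_N,b_lx).
\]
Put $\sigma=g_1\wedge\dots\wedge g_n$. In view of \eqref{eq:shuffle}, it suffices to prove that
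\begin{equation}\label{eq:goal}
\rho(V;f^0,\dots,f^n)=(1+(-1)^n)\,[Y,\sigma].
\end{equation}
We compute the classes $I_c$ for the integrand $\Theta_n$.

Consider a boundary divisor $D_\alpha$ of a piece of $V_{c,J}$ along which all $z_j$ with $j\in J$ vanish. Each function $y_m$ occurs $n+1$ times in the tuple $f$. If one of its indices is not in $J$, then $y_m$ is constant on $V_{c,J}$. In that case none of its indices is in $J$, since a non-zero constant cannot vanish along $D_\alpha$. If all of its indices are in $J$, then the corresponding coordinates $c_j$ all equal the value of $y_m$ along $D_\alpha$. The corresponding functions $z_j$ then coincide.

Suppose that the second case occurs for some $m$, and take the least such $m$. Then $j_0,\dots,j_n$ are the indices of $y_m$, and every $e_l-e_{l-1}$ maps to $0$ in $U(D_\alpha^\circ)$. So $D_\alpha$ does not contribute. The only remaining set $J$ which meets every $A_l$ is the set $J_0$ of indices of $b_0x,\dots,b_nx$.

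The variety $V_{c,J_0}$ is empty unless, in every block $A_l$, the first $N$ coordinates of $c$ are those of one point $s\in Y(\kappa(c))$. In that case it is a dense open subset of $\{s\}\times\Pb^1$. The functions $z_j$ with $j\in J_0$ have a common zero $x_0\in\Pb^1$ exactly when the remaining coordinates of $c$ are $b_0(s)x_0,\dots,b_n(s)x_0$. The point $x_0$ is then unique and rational, and
\[
z_{j_l}=\begin{cases}b_l(s)\,(x-x_0)&\text{if }x_0\neq\infty,\\ b_l(s)^{-1}x^{-1}&\text{if }x_0=\infty.\end{cases}
\]
All orders are $1$. The vector $e_l-e_{l-1}$ maps to $g_l(s)$ in the first case and to $g_l(s)^{-1}$ in the second.

We conclude that $I_c$ vanishes unless $c$ lies in the image of the immersion
\[
Y\times\Pb^1\longrightarrow(\Pb^1)^A,\qquad(s,x_0)\longmapsto\big(y(s),b_l(s)x_0\big)_{0\leq l\leq n}.
\]
On that image, $I_c$ is the class of the point with symbol $\sigma$ if $x_0\neq\infty$, and with symbol $(-1)^n\sigma$ if $x_0=\infty$. By Lemma \ref{lem:pointwise}(1),
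\[
I=[Y\times\Ab^1,\sigma]+(-1)^n[Y\times\{\infty\},\sigma].
\]
Pushing forward to $\Spec k$ and using (S3), we obtain \eqref{eq:goal}.
\end{proof}

Next we compare $\Symb_n(k)$ with Milnor $K$-theory. Recall that $K_n^M(k)_\Qb$ is the quotient of $\Lambda^nU(k)$ by the elements $a\wedge(1-a)\wedge\tau$, where $a\in k\setminus\{0,1\}$ and $\tau\in\Lambda^{n-2}U(k)$. This relation was not imposed in the definition of $\Symb_n(k)$, but it is a consequence of (S1)--(S3).

\begin{lemma}\label{lem:steinberg}
For $n\geq 2$, the rule $\sigma\mapsto[\Spec k,\sigma]$ induces a map $K_n^M(k)_\Qb\to\Symb_n(k)$.
\end{lemma}

\begin{proof}
Fix $a$ and $\tau$. We omit the factor $\tau$, which is present in every symbol below. Let $\alpha,\beta\in U(k)$ be the classes of $a$ and $1-a$, and put $\xi=[\Spec k,\alpha\wedge\beta]$. We must show that $\xi=0$.

Let $C=\Ab^1\setminus\{0,1,a\}$, and let $u_0,u_1,u_a\in U(C)$ be the classes of $x$, $x-1$ and $x-a$. Recall that $-1$ has class zero. The automorphism $x\mapsto 1-x$ of $\Ab^1\setminus\{0,1\}$ interchanges $u_0$ and $u_1$. Hence $[\Ab^1\setminus\{0,1\},u_0\wedge u_1]=0$. Removing the point $a$ gives
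\[
[C,u_0\wedge u_1]=-\xi .
\]
The curve $C$ has the automorphisms
\[
x\mapsto\frac ax,\qquad x\mapsto\frac{x-a}{x-1},\qquad x\mapsto\frac{a(x-1)}{x-a}.
\]
They pull $u_0\wedge u_1$ back to
\[
(\alpha-u_0)\wedge(u_a-u_0),\qquad(u_a-u_1)\wedge(\beta-u_1),\qquad(\alpha+u_1-u_a)\wedge(\beta+u_0-u_a),
\]
respectively. Expanding, one finds that the sum of these three symbols and $u_0\wedge u_1$ is $\alpha\wedge\beta$. Therefore
\[
-4\xi=[C,\alpha\wedge\beta]=[\Ab^1,\alpha\wedge\beta]-3\xi=-2\xi,
\]
and so $\xi=0$.
\end{proof}

\begin{lemma}\label{lem:trace}
There is a linear map $\tr\colon\Symb_n(k)\to K_n^M(k)_\Qb$, natural in $k$, which sends $[\Spec k,a_1\wedge\dots\wedge a_n]$ to $\{a_1,\dots,a_n\}$.
\end{lemma}

\begin{proof}
We use the stable $\infty$-categories of motivic sheaves with rational coefficients and their six operations \cite{cd}. Over $k$ there is an isomorphism of graded rings
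\[
\bigoplus_n\Hom(\Qb,\Qb(n)[n])\cong\bigoplus_nK_n^M(k)_\Qb,
\]
see \cite[Theorem 5.1]{mvw}.

Let $p\colon Y\to\Spec k$ be separated of finite type. A unit on $Y$ defines a morphism $\Qb_Y\to\Qb_Y(1)[1]$. These morphisms are additive in the unit, anticommute, and are compatible with pullback. So $\sigma\in\Lambda^nU(Y)$ defines a morphism $\Qb_Y\to\Qb_Y(n)[n]$. Applying $p_!$, we obtain a morphism
\[
\sigma\colon M\longrightarrow M\otimes\Qb(n)[n],\qquad M=p_!\Qb_Y .
\]
The motive $M$ is constructible, hence dualisable. We define $\tr[Y,\sigma]\in\Hom(\Qb,\Qb(n)[n])$ to be the trace of this morphism. It is linear in $\sigma$, compatible with extension of $k$, and has the required value for $Y=\Spec k$.

For (S2), let $\iota\colon Z\to Y$ be a closed immersion with open complement $j$. Evaluate the cofibre sequence of functors $p_!j_!j^*\to p_!\to p_!\iota_*\iota^*$ on the morphism $\Qb_Y\to\Qb_Y(n)[n]$. The result is a morphism of cofibre sequences whose three components are the morphisms attached to $Y\setminus Z$, $Y$ and $Z$. Traces of dualisable objects are additive for morphisms of cofibre sequences in a stable symmetric monoidal homotopy theory \cite{may,gps}, and (S2) follows. The twist by $\Qb(n)[n]$ is harmless here, since extension of scalars to the trivial square-zero extension $\Qb\oplus\Qb(n)[n]$ turns our morphisms into endomorphisms.

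For (S3), passing from $Y$ to $Y\times\Ab^1$ tensors the morphism $\sigma$ with the identity of $\Qb(-1)[-2]$. This object has dimension $1$, so the trace is unchanged.
\end{proof}

\begin{theorem}\label{thm1}
For even $n\geq 2$, the maps
\[
K_n^M(k)_\Qb\longrightarrow\Symb_n(k)\overset{i}{\longrightarrow}K_n(\Var)_\Qb
\]
are split injective, with retractions that are natural in $k$. For odd $n$, the map $i$ is zero.
\end{theorem}

\begin{proof}
The first map exists by Lemma \ref{lem:steinberg}, and $\tr$ is a retraction for it by Lemma \ref{lem:trace}. By Proposition \ref{prop:retract}, the map $r/(2\cdot n!)$ is a retraction for $i$. It is natural in $k$ because $h$ and the integral are. The last assertion is part of Proposition \ref{prop:in}.
\end{proof}

\begin{corollary}\label{cor}
Let $k$ be algebraically closed and let $n\geq 2$ be even. Then $K_n^M(k)$ is a direct summand of $K_n(\Var)$. For $k=\Cb$, this summand is a $\Qb$-vector space of dimension $2^{\aleph_0}$.
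\end{corollary}

\begin{proof}
The group $K_n^M(k)$ is uniquely divisible for $n\geq 2$ \cite[Chapter III, \S\S 6--7]{K-book}. So $\tr\circ\, r$ defines a homomorphism $K_n(\Var)\to K_n^M(k)$.

Let $W\subset k^\times$ be a complement to the roots of unity. It is a $\Qb$-vector space, so the reduced integral homology of $BW$ is rational. Hence $\pi_n(\Sigma^\infty BW)=\Lambda^nW$. The action of $W$ on $\Gm$ thus gives a homomorphism $\Lambda^nW\to K_n(\Var)$. By Proposition \ref{prop:retract}, its composition with $\tr\circ\, r$ is $2\cdot n!$ times the natural surjection $\Lambda^nW\to K_n^M(k)$. A $\Qb$-linear section of this composition exhibits $K_n^M(k)$ as a summand.

For $k=\Cb$, the symbols formed from distinct $n$-element subsets of a transcendence basis are linearly independent. This is seen by applying $d\log\colon K_n^M(\Cb)\to\Omega^n_{\Cb/\Qb}$. Since $K_n^M(\Cb)$ has cardinality at most $2^{\aleph_0}$, its dimension is as stated.
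\end{proof}

\section{Residues}

The trace sees a constant family $[Y,a_1\wedge\dots\wedge a_n]$ only through the Euler characteristic of $Y$. To recover more of $Y$, we apply the construction of \S\ref{sec:boundary} a second time.

\begin{proposition}\label{prop:res}
Let $F$ be a field and $n\geq 1$. There is a $K_0(\Var_F)$-linear map
\[
\res\colon\Symb_n(F(t))\longrightarrow\Symb_{n-1}(F)
\]
with the following property. For a finite extension $E/F(t)$ and $\tau\in\Lambda^{n-1}U(F)$, we have
\[
\res[\Spec E,t\wedge\tau]=\sum_v e_v\,[\Spec\kappa(v),\tau],
\]
where $v$ runs through the places of $E$ above $t=0$ and $e_v$ is the ramification index.
\end{proposition}

\begin{proof}
Let $V$ be an $F$-variety with a morphism $t\colon V\to\Gm$, and let $\sigma\in\Lambda^nU(V)$. Choose units $z=(z_0,\dots,z_m)$ with $z_0=t$, such that $\sigma$ is the image of some $\tilde\sigma\in\Lambda^n\Qb^{m+1}$. Put $\theta(w)=\iota_w\tilde\sigma$ if $w_0>0$, and $\theta(w)=0$ otherwise. Then $\theta(w)\in\Lambda^{n-1}(w^\perp)$, and we define
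\[
\res(V,\sigma)=\partial(V,z,\theta)\in\Symb_{n-1}(F).
\]
For $V$ smooth and quasi-projective, this is a sum over the boundary divisors $D_\alpha$ along which $t$ vanishes. The symbol on $D_\alpha^\circ$ is the restriction of the contraction of $\sigma$ with the linear form $\ord_{D_\alpha}$ on $U(V)$. This description does not involve $z$ or $\tilde\sigma$. Hence $\res(V,\sigma)$ is well defined and linear in $\sigma$. It satisfies (S2) by Proposition \ref{prop:boundary}.

Suppose that $V$ and another $F$-variety $Y$ are smooth and quasi-projective. A product of good compactifications is a good compactification of $Y\times V$. The boundary divisors along which $t$ vanishes have open strata $Y\times D_\alpha^\circ$. So
\[
\res(Y\times V,\sigma)=[Y]\cdot\res(V,\sigma),
\]
and by additivity this holds for all $Y$ and $V$. Taking $Y=\Ab^1$ gives (S3). We have thus constructed a $K_0(\Var_F)$-linear map $\Symb_n(\mathbb{G}_{m,F})\to\Symb_{n-1}(F)$.

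If $V$ lies over a finite subset of $\Gm$, then $t$ has order zero along every boundary divisor, so $\res(V,\sigma)=0$. By \eqref{eq:split} and passage to the limit, the map factors through $\Symb_n(F(t))$. The formula for $\Spec E$ is obtained by taking for $V$ a smooth curve with function field $E$.
\end{proof}

\section{Proof of the second theorem}

By a \emph{motivic realisation} we mean a map of spectra from $K(\Var)$ to the $K$-theory of geometric Voevodsky motives with integral coefficients, Nisnevich or \'etale, whose restriction to the groupoid of varieties is induced by the compactly supported motive $X\mapsto M^c(X)$. Such a map is constructed in \cite{bgn}, see also \cite[\S\S 2.4 and 3.3]{bg}. The mixed Hodge realisation used in \cite{bg} factors through it.

\begin{theorem}\label{thm2}
Let $n\geq 2$ be even.
\begin{enumerate}
\item The image of $i$ is annihilated by $[\Gm]$. It injects into $K_n(\Var)_\Qb[\Lb^{-1}]$ and maps to zero in $K_n(\Var)_\Qb[\Gm^{-1}]$.
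\item The classes $\langle a_1,\dots,a_n\rangle$ are killed by any motivic realisation.
\item Let $k_0\subset k$ be algebraically closed, and let $t_1,\dots,t_n\in k$ be algebraically independent over $k_0$. An element $\gamma\in K_0(\Var_{k_0})_\Qb$ annihilates $\langle t_1,\dots,t_n\rangle$ if and only if it is a multiple of $[\Gm]$. For $k=\Cb$, the annihilator of the Milnor summand in $K_0(\Var)_\Qb$ is the ideal $([\Gm])$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The map $i$ is $K_0(\Var)$-linear, and $\Lb=1+[\Gm]$ acts as the identity on $\Symb_n(k)$ by (S3). All three assertions follow.

(2) Let $k^\times$ act on $\Ab^1$ by multiplication. Its action on the origin factors through the trivial group. So \eqref{eq:cladd} gives $\cl_{\Gm}=\cl_{\Ab^1}$ in positive degrees. After realisation, $\cl_{\Ab^1}$ factors through the rational homology of the classifying space of the automorphisms of $M^c(\Ab^1)=\Zb(1)[2]$. This motive has endomorphism ring $\Zb$ and no negative self-extensions. The classifying space is therefore $B\{\pm1\}$, which is rationally acyclic.

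(3) Multiples of $[\Gm]$ annihilate the class by (1). Conversely, suppose that $\gamma\cdot\langle t_1,\dots,t_n\rangle=0$. Since $i$ is injective and $K_0(\Var)$-linear, we have
\[
\gamma\cdot[\Spec k,t_1\wedge\dots\wedge t_n]=0\qquad\text{in }\Symb_n(k).
\]
Put $L=k_0(t_1,\dots,t_n)$. The relation already holds over a finitely generated $L$-subalgebra of $k$. Restricting to a closed point, we see that it holds over a finite extension $E$ of $L$. Pushing forward to $\Spec L$, we obtain
\[
\gamma\cdot[\Spec E,t_1\wedge\dots\wedge t_n]=0\qquad\text{in }\Symb_n(L).
\]
Now apply the residue maps of Proposition \ref{prop:res} for the variables $t_1,\dots,t_n$ in turn. At each step, the class of a finite field extension is sent to a non-empty sum of such classes with positive coefficients, and the first entry of the symbol is removed. Since $k_0$ is algebraically closed, we end with
\[
N\gamma=0\qquad\text{in }\Symb_0(k_0)=K_0(\Var_{k_0})_\Qb/([\Gm])
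\]
for some integer $N>0$. Hence $\gamma$ is a multiple of $[\Gm]$.

Finally, every element of $K_0(\Var_\Cb)_\Qb$ comes from a countable algebraically closed subfield $k_0\subset\Cb$. The field $\Cb$ has infinite transcendence degree over $k_0$, so the last assertion follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{akmw} D.~Abramovich, K.~Karu, K.~Matsuki and J.~W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002), 531--572.

\bibitem{acampo} N.~A'Campo, \emph{La fonction z\^eta d'une monodromie}, Comment. Math. Helv. \textbf{50} (1975), 233--248.

\bibitem{bittner1} F.~Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. \textbf{140} (2004), 1011--1032.

\bibitem{bittner2} F.~Bittner, \emph{On motivic zeta functions and the motivic nearby fiber}, Math. Z. \textbf{249} (2005), 63--83.

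\bibitem{trace} A.~M.~Bohmann, T.~Gerhardt, C.~Malkiewich, M.~Merling and I.~Zakharevich, \emph{A trace map on higher scissors congruence groups}, Int. Math. Res. Not. (2024).

\bibitem{bg} O.~Braunling and M.~Groechenig, \emph{Classes in Zakharevich $K$-groups constructed from Quillen $K$-theory}, arXiv:2109.01136.

\bibitem{bgn} O.~Braunling, M.~Groechenig and A.~Nanavaty, \emph{The standard realizations for the $K$-theory of varieties}, arXiv:2107.01168.

\bibitem{cam} J.~A.~Campbell, \emph{The $K$-theory spectrum of varieties}, Trans. Amer. Math. Soc. \textbf{371} (2019), 7845--7884.

\bibitem{cwz} J.~A.~Campbell, J.~Wolfson and I.~Zakharevich, \emph{Derived $\ell$-adic zeta functions}, Adv. Math. \textbf{354} (2019), 106760.

\bibitem{cz} J.~A.~Campbell and I.~Zakharevich, \emph{D\'evissage and localization for the Grothendieck spectrum of varieties}, arXiv:1811.08014.

\bibitem{cll} A.~Chambert-Loir and F.~Loeser, \emph{Motivic height zeta functions}, Amer. J. Math. \textbf{138} (2016), 1--59.

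\bibitem{cd} D.-C.~Cisinski and F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer Monographs in Mathematics, Springer, 2019.

\bibitem{gps} M.~Groth, K.~Ponto and M.~Shulman, \emph{The additivity of traces in monoidal derivators}, J. K-Theory \textbf{14} (2014), 422--494.

\bibitem{glm} S.~M.~Gusein-Zade, I.~Luengo and A.~Melle-Hern\'andez, \emph{Integration over spaces of non-parametrized arcs and motivic versions of the monodromy zeta function}, arXiv:math/0407201.

\bibitem{igusa} K.~Igusa, \emph{Axioms for higher torsion invariants of smooth bundles}, J. Topol. \textbf{1} (2008), 159--186.

\bibitem{may} J.~P.~May, \emph{The additivity of traces in triangulated categories}, Adv. Math. \textbf{163} (2001), 34--73.

\bibitem{mvw} C.~Mazza, V.~Voevodsky and C.~Weibel, \emph{Lecture notes on motivic cohomology}, Clay Mathematics Monographs 2, Amer. Math. Soc., 2006.

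\bibitem{ng} M.~Ng, \emph{$K_1(\mathrm{Var})$ is presented by stratified birational equivalences}, arXiv:2510.20433.

\bibitem{K-book} C.~Weibel, \emph{The $K$-book}, Graduate Studies in Mathematics 145, Amer. Math. Soc., 2013.

\bibitem{zak} I.~Zakharevich, \emph{The $K$-theory of assemblers}, Adv. Math. \textbf{304} (2017), 1176--1218.

\bibitem{zakL} I.~Zakharevich, \emph{The annihilator of the Lefschetz motive}, Duke Math. J. \textbf{166} (2017), 1989--2022.

\end{thebibliography}

\end{document}
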